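\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\g}{\mathsf g}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Small data on the torus]{Instability of the vacuum and lifespan of small solutions for the cubic Dirac equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small smooth solutions of the cubic Dirac equation on the three-dimensional torus. For every mass and every $k\ge2$ we construct smooth data of size $\e$ in $H^k$ whose solutions become unbounded before time $C\e^{-2}\log(1/\e)$. Thus small data global existence fails, and the elementary lower bound $\e^{-2}$ for the lifespan is optimal up to a logarithm. The proof uses the Majorana decomposition to control an infinite cascade of focusing pulses. We also show that the Majorana condition, which gives open sets of global solutions on $\R^3$, is unstable on the torus.
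\end{abstract}

\maketitle

\section{Introduction}

We consider the Soler model \cite{So} on $\T^3=(\R/2\pi\mathbb Z)^3$:
\begin{equation}\label{soler}
-i\gamma^\mu\partial_\mu\psi+M\psi=(\psi^\dagger\gamma^0\psi)\psi,\qquad \psi|_{t=0}=\psi_0 .
\end{equation}
Here $\psi$ takes values in $\mathbb C^4$ and $M\in\R$. With $\alpha_j=\gamma^0\gamma^j$ and $\beta=\gamma^0$ the equation reads
\begin{equation}\label{ab}
\partial_t\psi+\alpha\cdot\nabla\psi=-i(M-\psi^\dagger\beta\psi)\beta\psi .
\end{equation}
All choices of Hermitian $4\times4$ Dirac matrices are unitarily equivalent. We use the Majorana representation
\[
\alpha_1=\sigma^3\otimes I,\quad \alpha_2=\sigma^1\otimes\sigma^1,\quad \alpha_3=\sigma^1\otimes\sigma^3,\quad \beta=\sigma^2\otimes I,
\]
where $\sigma^j$ are the Pauli matrices. The $\alpha_j$ are real symmetric and $J=-i\beta$ is real antisymmetric. We put $p_+=(1,0)\otimes(1,0)$ and $p_-=(0,1)\otimes(1,0)$. A smooth datum has a unique smooth solution on a maximal forward interval $[0,T^*(\psi_0))$, and its charge $\|\psi(t)\|_{L^2}$ is conserved.

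On $\R^3$ the small data problem is settled. After earlier work such as \cite{EV}, global existence and scattering in the critical space $H^1$ were proved in \cite{BH,BC}. See \cite{CH,CHN} for classes of large scattering solutions. On a compact manifold there is no decay, and the energy method gives only the lifespan $\e^{-2}$ for data of size $\e$. Global results on compact manifolds are available in \cite{CM} for models whose nonlinearity is smoothed by a Yukawa potential.

For Klein-Gordon equations and almost every mass, normal forms improve the lifespan by a power of $\e$ on tori \cite{De}, and by every power on Zoll manifolds \cite{BDGS}. In the opposite direction, \cite{CKSTT} finds large but finite growth of Sobolev norms for the cubic Schr\"odinger equation on $\T^2$. Singularity formation from small data in a confined geometry is the subject of the instability conjecture for anti-de Sitter space, proved for massless Vlasov matter in \cite{Mo}.

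These results suggest two questions about \eqref{soler}. Are all sufficiently small smooth solutions global? If this cannot be decided, does the lifespan at least exceed $\e^{-2}$ by a power of $\e$ for typical masses? We know of no earlier answer to either question.

\subsection{Lifespan of small solutions}
Both answers are negative, for every mass.

\begin{thm}\label{main}
Let $M\in\R$ and let $k\ge2$ be an integer. There are $c,C,\e_0>0$ such that the following hold for $0<\e<\e_0$.
\begin{enumerate}[(i)]
\item If $\psi_0$ is smooth and $\|\psi_0\|_{H^k}\le\e$, then $T^*(\psi_0)\ge c\e^{-2}$.
\item There is $\psi_0\in C^\infty(\T^3)$ with $\|\psi_0\|_{H^k}\le\e$ such that
\[
T^*(\psi_0)\le C\e^{-2}\log(1/\e),\qquad \limsup_{t\uparrow T^*}\|\psi(t)\|_{L^\infty}=\infty .
\]
\end{enumerate}
In particular, every neighbourhood of $0$ in $C^\infty(\T^3)$ contains data that blow up.
\end{thm}

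Part (i) is standard. Part (ii) does not follow by rescaling a large singular solution, since the period is fixed and $k$ lies above the scaling index. We do not know whether the logarithm is necessary, and we make no claim about generic data.

\subsection{Majorana condition}
In our representation the Majorana condition says, up to a constant phase, that $\re\psi=0$. Then $\psi^\dagger\beta\psi=0$ and the evolution is linear \cite{CG}. On $\R^3$, Candy and Herr \cite{CH} proved scattering when the real and imaginary parts have $H^1$ norms $\mathtt a$ and $\mathsf A$ with $\mathtt a\mathsf A$ small. Cho, Hong and Lee \cite{CHL} proved the corresponding result for a Hartree-type nonlinearity. On the torus the same product determines the blow-up time.

\begin{thm}\label{maj}
Let $M\in\R$ and $k\ge2$. Let $T(\mathtt a,\mathsf A)$ be the infimum of $T^*(\psi_0)$ over smooth data with $\|\re\psi_0\|_{H^k}\le\mathtt a$ and $\|\im\psi_0\|_{H^k}\le\mathsf A$. If $\mathtt a,\mathsf A>0$ and $\mathtt a\mathsf A$ is small, then
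\[
\frac{c}{\mathtt a\mathsf A}\le T(\mathtt a,\mathsf A)\le\frac{C}{\mathtt a\mathsf A}\log\frac1{\mathtt a\mathsf A}.
\]
Moreover, there is an integer $\xi\ge1$ such that every Majorana datum $i\mathsf A\sin(\xi x_3)p_+$ is a limit in $H^k$ of smooth data that blow up.
\end{thm}

We use two ideas from \cite{CHL,CH}. The first is that the nonlinear potential is bilinear in the two Majorana components. This gives an $SL_2(\R)$ symmetry, first noticed by Galindo \cite{Ga} (see also \cite{BoCo}), which turns a strong Majorana wave into a wave of unit size. We change the $SL_2(\R)$ frame from one wave to the next. The crude energy estimate then matches the true growth of high frequency perturbations up to a constant. The second idea is that smallness of an $L^4_{t,x}$ norm can replace smallness of the data. It keeps our strong waves close to linear ones.

The construction starts from a small plane wave that carries both signs of the energy. It amplifies high frequencies at the rate $\e^2$. The amplified waves focus into a chain of Majorana pulses. This chain amplifies a much smaller perturbation, which focuses into the next chain, and so on. The general scheme, in which each layer amplifies the next, comes from fluid mechanics \cite{CMZ,OA,ABC}. The pulses are built from Bateman's solutions of the wave equation, known as focus wave modes \cite{Br,Ki}.

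\subsection*{Organisation}
Section \ref{s2} deduces Theorem \ref{main} from Propositions \ref{start} and \ref{step}. Section \ref{s3} contains preliminaries. Section \ref{s4} shows how an amplifying solution produces a chain, and Section \ref{s5} proves the two propositions. Theorem \ref{maj} is proved in Section \ref{s6}.

\subsection*{Notations}
\begin{enumerate}
\item Functions on $\T^3$ are regarded as periodic functions on $\R^3$, and $x_\perp=(x_2,x_3)$. We abbreviate $\|f\|_I=\|f\|_{L^2(I;L^\infty(\T^3))}$ and $D=\partial_t+\alpha\cdot\nabla$.
\item The standard basis of $\R^2$ is $e_1,e_2$, and $a\wedge b=a_1b_2-a_2b_1$. For $R\in SL_2(\R)$ the operator norm satisfies $\|R^{-1}\|=\|R\|$.
\item For $\vs=\pm1$, $\Pi_\vs$ is the orthogonal projection onto $E_\vs=\ker(\alpha_1-\vs)$. A \emph{ray} of direction $\vs$ is a line $t\mapsto(t,x_0+\vs t,0,0)$.
\item $P\ge100$ is a large absolute integer, fixed in Section \ref{s4}. Constants in $\lesssim$ may depend on $M$, $P$, the Sobolev indices and the numbers of pulses. They never depend on the scales $\e,\theta$.
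\end{enumerate}

\section{Proof of Theorem \ref{main}}\label{s2}

\subsection{Local theory}
Write $\psi=(\varphi+i\chi)/\sqrt2$ with $\varphi,\chi$ real, and let $\Psi=\varphi\otimes e_1+\chi\otimes e_2\in\R^4\otimes\R^2$. The Dirac matrices act on the first factor. Equation \eqref{ab} becomes
\begin{equation}\label{real}
D\Psi=\mathcal N(\Psi):=(M+\varphi\cdot J\chi)J\Psi .
\end{equation}
Let $R\in SL_2(\R)$ act on the second factor. Since $J$ is antisymmetric, $\mathcal N(R\Psi)=R\mathcal N(\Psi)$. Hence $R\Psi$ is a solution whenever $\Psi$ is. We call $R$ a \emph{frame}.

The matrix $\rho=I\otimes\sigma^3$ commutes with $\alpha_1,\alpha_3,J$ and anticommutes with $\alpha_2$. We call $\Psi$ \emph{symmetric} if $\Psi(t,x_1,-x_2,x_3)=\rho\Psi(t,x)$. The flow preserves this property. All solutions that we construct are smooth and symmetric.

\begin{lem}\label{energy}
Let $\Psi,\Phi$ be smooth solutions on an interval $I$, let $R$ be a frame, and let $t,t'\in I$. Then
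\begin{align*}
\|R\Psi(t)\|_{H^r}&\le \exp(C_r\|R\Psi\|_I^2)\,\|R\Psi(t')\|_{H^r},\\
\|R(\Psi-\Phi)(t)\|_{L^2}&\le \exp(C\|R\Psi\|_I^2+C\|R\Phi\|_I^2)\,\|R(\Psi-\Phi)(t')\|_{L^2}.
\end{align*}
A solution can be continued in either time direction as long as $\|\Psi\|_I$ stays finite.
\end{lem}

\begin{proof}
We may take $R=I$. The operator $\alpha\cdot\nabla-MJ$ is skew-adjoint. The claims follow from the tame product estimate and Gronwall's inequality.
\end{proof}

The same computation gives $\frac d{dt}\|\Psi\|_{H^k}\le C\|\Psi\|_{H^k}^3$ for $k\ge2$. This proves Theorem \ref{main}(i).

\subsection{Chains}
To a small \emph{scale} $\theta>0$ we attach
\[
\lambda=\theta^{-10},\qquad \ell=\theta^8,\qquad d=\theta^2,\qquad G=\theta^{-1/P}.
\]
Fix an entire function $F$ with $\widehat F\in C_c^\infty(-1,1)$ and $\|F\|_{L^2(\R)}=2$. Given a direction $\vs$ and a \emph{focus} $(t_*,x_*,0,0)$, put
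\begin{gather*}
u=t-t_*-\vs(x_1-x_*),\qquad v=t-t_*+\vs(x_1-x_*),\\
q=\ell-iv,\qquad S=u+i|x_\perp|^2/q .
\end{gather*}
For $l\in\{2,3\}$ and $a\in\{0,2,3\}$ define
\begin{gather*}
Y_0=\frac{\ell\, e^{i\lambda S}F(S/d)}{2i\lambda\sqrt d\,q},\qquad Y_l=\frac{x_l}{q}Y_0,\\
Z_a=2\partial_uY_a,\qquad \cW_a=Z_a-\alpha_2\partial_2Y_a-\alpha_3\partial_3Y_a .
\end{gather*}
The \emph{pulse} $W$ is the periodization in $x$ of $\re\cW_0p_\vs$. It is symmetric. Its \emph{central ray} is $\{u=0,\,x_\perp=0\}$. Its \emph{crossing rays} are the lines $\{v=\text{const},\,x_\perp=0\}$ with $-\ell\le v\le0$, and they have direction $-\vs$.

Lemmas \ref{pulse} and \ref{lens} give an absolute constant $B$ with
\begin{equation}\label{Wsize}
\tfrac12\le\|W\|_I\le B-2\quad\text{if}\quad [t_*-\tfrac\theta2,t_*+\tfrac\theta2]\subset I\subset[t_*-1,t_*+1].
\end{equation}

\begin{defn}
A \emph{chain} of scale $\theta$ and length $N$ is a solution $\Psi$ on $[\tau_0,\tau_N]$ together with the following objects.
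\begin{enumerate}[(C1)]
\item Times $\tau_0<t_1<\tau_1<\dots<t_N<\tau_N$, with consecutive gaps at least $\theta$ and $\tau_N-\tau_0\le3G^{-8}$. The intervals $I_j=[\tau_{j-1},\tau_j]$ are the \emph{windows}.
\item Pulses $W_j$ of scale $\theta$ with focal times $t_j$. They have the same direction $\vs$, and their foci lie on one ray of direction $-\vs$.
\item Frames $R_j$ with $\|R_j\|\le G$ and $R_{j+1}=\left(\begin{smallmatrix}1&G\\0&1\end{smallmatrix}\right)R_j$, such that
\[
\|R_j\Psi-W_j\otimes e_2\|_{I_j}\le G^{-1}.
\]
\end{enumerate}
The chain is \emph{regular} if $\|\Psi(\tau_0)\|_{L^2}\le G$ and $\|\Psi(\tau_0)\|_{H^{K}}\le\lambda^{K+N}$, where $K=K_N:=400(N+4)$.
\end{defn}

By interpolation, a regular chain satisfies
\begin{equation}\label{interp}
\|\Psi(\tau_0)\|_{H^r}\le G\lambda^{2r},\qquad 0\le r\le K_N .
\end{equation}
The next two propositions are proved in Section \ref{s5}.

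\begin{prop}\label{start}
Let $k\ge2$, $L=10P^2k+2$ and $N\ge L$. There is an integer $\xi\ge1$ with the following property. For all small $\e$ there is a solution $\Psi$ on an interval $[0,\tau_N]$ whose restriction to $[\tau_0,\tau_N]$ is a regular chain of scale $\e^{P^2}$ and length $N$. Furthermore,
\begin{gather*}
\tau_0\le L\e^{-2}\log(1/\e)+1,\qquad \|\Psi\|_{[0,\tau_0]}^2\le5L\log(1/\e),\\
\|\Psi(0)-2\e\, p_+\otimes(\cos\xi x_3,\sin\xi x_3)\|_{H^k}\le2\e^2 .
\end{gather*}
\end{prop}

\begin{prop}\label{step}
For each $N\ge2$ there is $\theta(N)>0$ with the following property. Let $\Psi$ be a regular chain of length $N$ and scale $\e\le\theta(N)$, starting at time $s$. Let $N'\in\{N,N+1\}$, $\theta=\e^P$ and $\lambda=\theta^{-10}$. Then there are a time $s'$ in the last window of $\Psi$ and a solution $\Psi'$ starting at $s$ such that:
\begin{enumerate}[(a)]
\item $\Psi'$ is a chain of scale $\theta$ and length $N'$ on an interval starting at $s'$;
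\item $\|\Psi'(s)-\Psi(s)\|_{H^r}\le\e^{(N-1)/P}\lambda^r$ for $r\le K_N$, and this norm is at most $C_{r,N}\lambda^r$ for every $r$;
\item $\|\Psi'-\Psi\|_{[s,s']}\le\theta^{1/3}$.
\end{enumerate}
\end{prop}

\subsection{Proof of blow-up}
Fix $k\ge2$. Choose $N_2$ large in terms of $k$ and $P$, and then take $\e$ small. Put
\[
\theta_n=\e^{P^n},\qquad \lambda_n=\theta_n^{-10},\qquad G_n=1/\theta_{n-1}.
\]
Let $\Psi_2$ be given by Proposition \ref{start} with $N=N_2$, and let $s_2$ be the starting time of its chain.

\emph{Step 1: an infinite sequence of chains.}
Suppose that $\Psi_n$ is a regular chain of scale $\theta_n\le\theta(N)$ and length $N=N_n$, starting at $s_n$. Proposition \ref{step} gives $\Psi_{n+1}$ and $s_{n+1}$. By (C3), \eqref{Wsize} and (c),
\begin{equation}\label{Bbound}
\|R_j\Psi_{n+1}\|_{I_j\cap[s_n,s_{n+1}]}\le B
\end{equation}
for the frames and windows of $\Psi_n$. Lemma \ref{energy} and (b) give, for every $r$ and either choice of $N'$,
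\[
\|\Psi_{n+1}(s_{n+1})\|_{H^r}\le C_{r,N}G_n^{N+1}\big(\|\Psi_n(s_n)\|_{H^r}+\lambda_{n+1}^r\big).
\]
Thus $X_n=\lambda_n^{-r-N}\|\Psi_n(s_n)\|_{H^r}$ satisfies
\begin{equation}\label{rec}
X_{n+1}\le C_{r,N}\lambda_n^{-1}(X_n+1).
\end{equation}
Charge conservation and (b) give $\|\Psi_{n+1}\|_{L^2}\le G_n+1\le G_{n+1}$. After decreasing $\theta(N)$, we see from \eqref{rec} with $r=K_N$ that the choice $N'=N$ always yields a regular chain.

We choose $N'=N+1$ whenever this yields a regular chain and $\theta_{n+1}\le\theta(N+1)$. Otherwise we choose $N'=N$. If $N_n$ were eventually constant, \eqref{rec} with $r=K_{N+1}$ would give $X_n\to0$, and we would eventually choose $N+1$. Hence $N_n\to\infty$. By (C1), the times $s_n$ increase to a limit $T_*\le L\e^{-2}\log(1/\e)+2$.

\emph{Step 2: continuation back to time zero.}
Divide $[0,s_2]$ into $O(L\log(1/\e))$ windows on which $\|\Psi_2\|_I\le B$, and give them the identity frame. On $[s_n,s_{n+1}]$ use the windows and frames of the chain $\Psi_n$. Denote the frame of a window $I$ by $R_I$. The number of windows before $s_n$ is $m_n\le CL\log(1/\e)+nN_n$.

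Consider solutions on $[t,s_n]$ with $\|R_I\Phi\|_{I\cap[t,s_n]}\le B+1$ on all these windows. By Lemma \ref{energy}, going back from $s_n$ to $t$ multiplies their $H^{2r}$ norms and their $L^2$ distances by at most
\begin{equation}\label{Gamma}
C_r^{m_n}\prod_{2\le j<n}(2G_j)^{N_j+1}\le (4C_r)^{m_n}G_n^{2N_n/(P-1)}\le G_n^{N_n/10}.
\end{equation}
For $r\le k$ the last inequality holds for all $n\ge2$, because $N_2$ is large compared with $L\log(4C_r)$ and $\e$ is small. For each larger $r$ it holds for large $n$.

At time $s_n$, the solutions $\Psi_n$ and $\Psi_{n+1}$ differ by at most $G_n^{1-N_n}$ in $L^2$. If $2r\le K_{N_n}$, their $H^{2r}$ norms are at most $2\lambda_{n+1}^{2r+1}$, by \eqref{interp} and (b). Also $\lambda_{n+1}=G_n^{10P^2}$. As long as both solutions obey the bound $B+1$, interpolation and \eqref{Gamma} therefore give
\begin{equation}\label{cauchy}
\|\Psi_{n+1}(t)-\Psi_n(t)\|_{H^r}\le G_n^{-N_n/4},\qquad t\le s_n,
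\end{equation}
provided $N_n\ge100P^2(r+1)$. Again this covers all $n\ge 2$ when $r\le k$, and all large $n$ for any $r$.

We claim that $\Psi_n$ extends to $[0,s_n]$, with $\|R_I\Psi_n\|_I\le B+1-2^{-n}$ on every window there. This holds for $n=2$. Assume it for $n$ and solve for $\Psi_{n+1}$ backwards from $s_n$. While $\Psi_{n+1}$ obeys the bound $B+1$, estimate \eqref{cauchy} with $r=2$ gives
\[
\|R_I(\Psi_{n+1}-\Psi_n)\|_I\lesssim\e^{-2}G_n^{1-N_n/4},
\]
which is less than $2^{-n-1}$. By continuity $\Psi_{n+1}$ reaches time zero. Together with \eqref{Bbound} this proves the claim.

\emph{Step 3: the limit.}
By \eqref{cauchy}, the sequence $\Psi_n$ converges in every $H^r$, locally uniformly on $[0,T_*)$. The limit $\Psi$ is a smooth solution with
\begin{equation}\label{data}
\|\Psi(0)-2\e\,p_+\otimes(\cos\xi x_3,\sin\xi x_3)\|_{H^k}\le3\e^2 .
\end{equation}
Let $I$, $R$, $W$ be the first window, frame and pulse of the chain $\Psi_n$. By (C3), (c) and \eqref{cauchy}, we have $\|R\Psi-W\otimes e_2\|_I\to0$ as $n\to\infty$. So $\|R\Psi\|_I\ge1/3$ for large $n$. Since $|I|\le3G_n^{-8}$ and $\|R\|\le G_n$,
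\[
\sup_{t\in I}\|\Psi(t)\|_{L^\infty}\gtrsim G_n^3\to\infty .
\]
Hence $T_*$ is the lifespan of $\Psi$. Replacing $\e$ by a small constant multiple of $\e$ proves Theorem \ref{main}(ii). \qed

\section{Preliminaries for Propositions \ref{start} and \ref{step}}\label{s3}

\subsection{Pulses}
Let $\tau=1+|t-t_*|$ and assume $\tau\le\theta^{-1/2}$. Define
\[
\mathsf y=\frac{|x_\perp|}{\theta|q|},\qquad \mathsf u=\frac{u}{\tau d},\qquad
\mathsf m_A=\frac{\ell}{\sqrt d\,|q|}\langle\mathsf y\rangle^{-A}\langle\mathsf u\rangle^{-A}.
\]
We write $f=O_*(\kappa)$ if $|f|\le C_A\kappa\,\mathsf m_A$ for every $A$.

\begin{lem}\label{pulse}
Let $a\in\{0,2,3\}$ and $l,l'\in\{2,3\}$.
\begin{enumerate}[(i)]
\item $D(\cW_a\bb)=0$ for every constant $\bb\in E_\vs$.
\item $\partial_{t,x}^\gamma Y_a=O_*(\lambda^{|\gamma|-1})$ for every multi-index $\gamma$. Moreover
\[
Z_l=\frac{x_l}{q}Z_0=O_*(\theta),\qquad \partial_lY_0=iZ_l,\qquad \partial_lY_{l'}=O_*(\theta^2).
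\]
\item If $f=O_*(1)$, then $uf=O_*(\tau\theta^2)$ and $x_lf=O_*(\tau\theta)$.
\item For a large absolute $A$, the periodization $\mathsf m$ of $\mathsf m_A$ satisfies
\begin{gather*}
\|\mathsf m(t)\|_{L^2}\lesssim\tau\theta^9,\qquad
\|\mathsf m(t)\|_{L^\infty}\lesssim\frac{\tau}{\sqrt d\,\langle(t-t_*)/d\rangle},\\
\|\mathsf m\|_{L^4(I\times\T^3)}\lesssim\theta^6\sup_I\tau .
\end{gather*}
Translates centred at distance at least $1$ contribute $O(\theta^{100})$ in total.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Box=4\partial_u\partial_v-\Delta_\perp$. Direct differentiation gives $\Box(q^{-1}e^{i\kappa S})=0$ for $\kappa>0$. Applying $\partial_l$ shows that $x_lq^{-2}e^{i\kappa S}$ is also a solution. Each $Y_a$ is a superposition of these functions with $|\kappa-\lambda|\le1/d$. For $\bb\in E_\vs$ we have $\cW_a\bb=(\partial_t-\alpha\cdot\nabla)(Y_a\bb)$. This proves (i).

Since $\lambda\ell\theta^2=1$ and $d=\theta^2$,
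\[
\lambda\im S=\mathsf y^2,\qquad \re S/d=u/d-v\mathsf y^2 .
\]
From $v=2(t-t_*)-u$ we get $|u|/d\le|\re S|/d+2\tau\mathsf y^2$. Every derivative of $F$ is bounded by $C_Ae^{|\im\zeta|}\langle\zeta\rangle^{-A}$, and $\lambda d\ge2$. Hence
\[
|e^{i\lambda S}F^{(j)}(S/d)|\lesssim\langle\mathsf y\rangle^{-A}\langle\mathsf u\rangle^{-A}\quad\text{for every }A .
\]
Each differentiation of $Y_a$ costs at most $C\lambda\langle\mathsf y\rangle^2$, because $|x_\perp/q|=\theta\mathsf y$ and $|q|^{-1}\le\lambda\theta^2$. The rest of (ii) follows from $\partial_uS=1$, $\partial_lS=2ix_l/q$ and
\[
\partial_lY_{l'}=\delta_{ll'}Y_0/q+ix_{l'}Z_l/q .
\]
Part (iii) follows from $|q|\lesssim\tau\langle\mathsf u\rangle$.

For (iv), integrate first in $x_\perp$. This gives
\[
\|\mathsf m_A(t)\|_{L^2(\R^3)}^2\lesssim\tau\ell^2\theta^2,\qquad
\|\mathsf m_A\|^4_{L^4(I\times\R^3)}\lesssim\ell^3\sup_I\tau .
\]
The $L^\infty$ bound follows because $\max(|u|,|v|)\ge|t-t_*|$. At distance $r\ge1$ from the central ray we have $\langle\mathsf y\rangle\langle\mathsf u\rangle\gtrsim r\theta^{-1/2}$. Thus $\mathsf m_A\lesssim\theta^{100}r^{-4}$ there, and the bounds survive periodization.
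\end{proof}

\subsection{Transport along rays}
Let $\cL=\mathcal N'(\Psi)$, so that $Dy=\cL y$ is the linearized equation. Explicitly,
\[
\cL y=(M+\varphi\cdot J\chi)Jy+(y_1\cdot J\chi+\varphi\cdot Jy_2)J\Psi,\qquad y=y_1\otimes e_1+y_2\otimes e_2 .
\]
On a ray, a symmetric solution has the form $\Psi=p_+\otimes a_++p_-\otimes a_-$ with $a_\pm\in\R^2$. There $\varphi\cdot J\chi=a_-\wedge a_+$. Note that $Jp_\pm=\pm p_\mp$ and $\Pi_\vs J\Pi_\vs=0$.

Consider $\dot\bb=\Pi_\vs\cL\bb$ for $\bb\in E_\vs\otimes\R^2$ along a ray of direction $\vs$. The right side vanishes when $\rho\bb=-\bb$. For $\bb=p_\vs\otimes b$ we obtain the \emph{ray equation}
\begin{equation}\label{ray}
\dot b=(b\wedge a)\,a,\qquad a=a_{-\vs}.
\end{equation}
It is invariant under changes of frame.

\begin{lem}\label{lens}
Let $W$ be a pulse of small scale $\theta$. Let $I\supset[t_*-\frac\theta2,t_*+\frac\theta2]$ be an interval with $|I|\le\frac14$, and suppose $\|R\Psi-W\otimes e_2\|_I\le\delta\le1$. Along the crossing ray with label $v$, the transfer matrix of $Rb$ across $I$ is
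\[
\begin{pmatrix}1&0\\ (1+v^2/\ell^2)^{-1}&1\end{pmatrix}+O(\delta+\theta),
\]
with an absolute constant.
\end{lem}

\begin{proof}
Let $\vs$ be the direction of $W$. On the ray, $W=hp_\vs$, where $h=\re Z_0+O(\theta^{100})$ and
\[
Z_0=\frac{\ell\,e^{i\lambda u}}{\sqrt d\,q}\Big(F(u/d)+\frac{F'(u/d)}{i\lambda d}\Big).
\]
Here $q$ is constant and $dt=du/2$. The Fourier support of $F$ gives $\int e^{2i\lambda u}F(u/d)^2du=0$. Therefore
\[
\int_Ih^2dt=(1+v^2/\ell^2)^{-1}+O(\theta).
\]
Taking $v=0$ proves the lower bound in \eqref{Wsize}. The upper bound there follows from Lemma \ref{pulse}.

In the frame $R$ we have $a=he_2+O_{L^2(I)}(\delta)$. So the coefficient matrix of \eqref{ray} is $h^2\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)+O_{L^1(I)}(\delta)$, and Gronwall's inequality concludes the proof.
\end{proof}

\subsection{Auxiliary estimate}
Let $Q$ be a smooth Fourier cutoff to frequencies at most $2\nu$, equal to the identity on frequencies at most $\nu$, where $\nu\ge1$.

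\begin{lem}\label{str}
If $Dz=F_1+F_2$ on $I\times\T^3$, with $|I|\le1$ and $t_0\in I$, then
\[
\|Qz\|_{L^\infty L^2}+\nu^{-1.01}\|Qz\|_I\lesssim\|z(t_0)\|_{L^2}+\|F_1\|_{L^1L^2}+\nu^{1/2}\|F_2\|_{L^{4/3}_{t,x}} .
\]
\end{lem}

\begin{proof}
On $\R^3$, at a dyadic frequency $\mu$, the Strichartz estimates for the wave equation \cite{KT} give
\[
\|z\|_{L^pL^r}\lesssim\mu^{2/p}\big(\|z(t_0)\|_{L^2}+\|F_1\|_{L^1L^2}+\mu^{1/2}\|F_2\|_{L^{4/3}}\big)
\]
for $\frac1p+\frac1r=\frac12$ and $p>2$. Take $r=2$ and $r=200$. Bernstein's inequality, H\"older's inequality in time and dyadic summation give the lemma on $\R^3$.

On $\T^3$, restrict the data and the sources to a fundamental cube and solve on $\R^3$. That solution has support in a fixed ball, and $z$ is its periodization. Outside a larger ball, the rapid decay of the kernel of $Q$ bounds its contribution by $\langle x\rangle^{-4}$ times its $H^{-10}$ norm. This norm is bounded by the right side of the asserted estimate.
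\end{proof}

\section{Amplification I: Insertion of pulses}\label{s4}

In this section $\e$ is small, and pulses that we insert have scale $\theta=\e^P$ and frequency $\lambda=\theta^{-10}$. We write $A\preceq A'$ if $A\lesssim\e^{-c}A'$ for a numerical constant $c$ that does not depend on $P$, $N$ or $K$. Only finitely many such $c$ occur in the paper. We fix $P$ so large that $c\le P/200$ for all of them. Thus a power of $\theta$ absorbs every such loss.

\begin{defn}
A \emph{background} of scale $\e$ and order $K$ is a solution $\Psi$ on $I=[s,s^*]$, where $|I|\le\e^{-100}$, together with a nondecreasing \emph{gain} $\g:I\to(0,1]$, such that:
\begin{enumerate}[(B1)]
\item $\|\Psi(t)\|_{H^r}\le\e^{-100(1+r)}$ for $r\le K$;
\item solutions of $Dy=\cL y$ satisfy $\|y(t)\|_{L^2}\le\e^{-100}\frac{\g(t)}{\g(t')}\|y(t')\|_{L^2}$ for $t'\le t$;
\item solutions of \eqref{ray}, along any ray, satisfy $|b(t)|\le\e^{-100}\frac{\g(t)}{\g(t')}|b(t')|$ for $t'\le t$.
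\end{enumerate}
\end{defn}

\subsection{The insertion estimate}

\begin{prop}\label{insert}
Let $n\le N$ and $K\ge400(N+3)$, and let $\e$ be small in terms of $N,K$. Let $\Psi$ be a background of scale $\e$ and order $K$ with $\g\ge\theta^N$. Assume the following.
\begin{itemize}
\item The times $s\le s'=\tau_0<t_1<\tau_1<\dots<t_n<\tau_n=s^*$ satisfy $s^*-s'\le1$, and consecutive gaps from $\tau_0$ onward are at least $\theta$. Put $I_i=[\tau_{i-1},\tau_i]$.
\item $W_i$ is a pulse of scale $\theta$ with focal time $t_i$. The function $b_i$ solves \eqref{ray} along its central ray, and $|b_i|\le\e^{-300}\g$.
\item The frames $R_i$ satisfy $\|R_i\|\le1/\e$, $\|R_{i+1}R_i^{-1}\|\le2/\e$ and
\begin{equation}\label{hyp}
\|R_i\Psi\|_{I_i}+\sup_{I_i}|R_ib_i-e_2|\le\e^{5/4}.
\end{equation}
\end{itemize}
Then the solution with $\Psi'(s)=\Psi(s)+\sum_iW_i(s)\otimes b_i(s)$ exists on $I$, and
\begin{gather}
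\|\Psi'-\Psi\|_{[s,s']}\le\theta^{1/3},\qquad \|R_i\Psi'-W_i\otimes e_2\|_{I_i}\le\e,\label{out1}\\
\|\Psi'(t)-\Psi(t)\|_{H^r}\le\lambda^r\g(t)\qquad(s\le t\le s',\ r\le K).\label{out2}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1: an approximate solution of the linearized equation.}
Fix $i$, and let $\vs$ be the direction of $W_i$. Let $\cL_0(t)$, $\cL_2(t)$ and $\cL_3(t)$ be the values of $\cL$, $\partial_2\cL$ and $\partial_3\cL$ on the central ray. By (B1) and the equation, all space-time derivatives of $\cL$ of order at most two are $\preceq1$.

We look for $\bb_a(t)\in E_\vs\otimes\mathbb C^2$ and $\cc_a(t)\in E_{-\vs}\otimes\mathbb C^2$, and set
\[
\widetilde w_i=\sum_{a\in\{0,2,3\}}(\cW_a\bb_a+Y_a\cc_a).
\]
Take $\bb_0=p_\vs\otimes b_i$ and $\cc_0=\Pi_{-\vs}\cL_0\bb_0$. By \eqref{ray}, $\dot\bb_0+\cc_0=\cL_0\bb_0$. For $l=2,3$ put
\[
\mathbf f_l=i\alpha_l(\dot\bb_0-\cc_0)-i\cL_0\alpha_l\bb_0-2i(t-t_i)\cL_l\bb_0,
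\]
and solve
\[
\dot\bb_l+\cc_l=\cL_0\bb_l+\mathbf f_l,\qquad \bb_l(s)=0 .
\]
The $E_\vs$ component of this system is an ordinary differential equation for $\bb_l$, and the other component defines $\cc_l$. By (B3) and Duhamel's formula, all $\bb_a,\cc_a$ and their first derivatives are $\preceq\g$.

For $\cc\in E_{-\vs}$ we have $D(Y\cc)=2\partial_uY\cc+\sum_l\partial_lY\alpha_l\cc+Y\dot\cc$. Lemma \ref{pulse} now gives, modulo terms that are $O_*(\e^{-c}\theta^2\g)$,
\begin{align*}
\widetilde w_i&\equiv Z_0\bb_0+\textstyle\sum_lZ_l(\bb_l-i\alpha_l\bb_0),\\
D\widetilde w_i&\equiv Z_0(\dot\bb_0+\cc_0)+\textstyle\sum_lZ_l(\dot\bb_l+\cc_l-i\alpha_l\dot\bb_0+i\alpha_l\cc_0).
\end{align*}
We also have
\[
|\cL-\cL_0-x_2\cL_2-x_3\cL_3|\preceq|u|+|x_\perp|^2,\qquad x_lZ_0=\big(\ell+iu-2i(t-t_i)\big)Z_l .
\]
With Lemma \ref{pulse}(iii), these give
\[
\cL\widetilde w_i\equiv Z_0\cL_0\bb_0+\textstyle\sum_lZ_l\big(\cL_0\bb_l-i\cL_0\alpha_l\bb_0-2i(t-t_i)\cL_l\bb_0\big)\equiv D\widetilde w_i .
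\]

Let $w$ be the periodization of $\re\sum_i\widetilde w_i$, and let $\mathcal E=Dw-\cL w$. Lemma \ref{pulse}(iv) yields
\begin{gather}
\|\mathcal E(t)\|_{L^2}\preceq\theta^{11}\g(t),\qquad \|w(t)\|_{H^r}\preceq\theta^9\lambda^r\g(t),\qquad \|w/\g\|_{L^4_{t,x}}\preceq\theta^6,\label{w1}\\
\Big\|w-\sum_iW_i\otimes b_i\Big\|_I\preceq\theta,\qquad \|W_i\|_{I\setminus I_i}\preceq\theta^{1/2}.\label{w2}
\end{gather}

Put $y=\Psi'-\Psi$ and $z=y-w$. At time $s$ only the terms $Y_a\cc_a$ contribute to $z$, so $\|z(s)\|_{L^2}\preceq\theta^{11}\g(s)$. Moreover
\[
Dy=\cL y+\cR,\qquad Dz=\cL z-\mathcal E+\cR,
\]
where $\cR=\mathcal N(\Psi+y)-\mathcal N(\Psi)-\cL y$. We argue by continuity. All estimates below are on an interval $[s,t^*]\subset I$ on which $\Psi'$ exists and
\begin{equation}\label{boot}
\|z\|_{[s,t^*]}\le\theta^{1/2}.
\end{equation}

\emph{Step 2: high norms.}
By \eqref{w2} and \eqref{boot}, $\|y\|_{[s,s']}\preceq\theta^{1/2}$. On $I_i$ we write
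\begin{align*}
R_i\Psi'-W_i\otimes e_2={}&R_i\Psi+W_i\otimes(R_ib_i-e_2)+\sum_{j\ne i}W_j\otimes R_ib_j\\
&+R_i\Big(w-\sum_jW_j\otimes b_j\Big)+R_iz .
\end{align*}
Then \eqref{hyp}, \eqref{Wsize}, \eqref{w2} and \eqref{boot} give \eqref{out1}.

Let $[f]=\|f\|_{L^2}+\lambda^{-K}\sum_{|\gamma|=K}\|\partial^\gamma f\|_{L^2}$. For $|\gamma|=K$, the tame commutator estimate and (B1) give
\begin{align*}
\lambda^{-K}\|\partial^\gamma(\cL y)-\cL\partial^\gamma y\|_{L^2}
&\lesssim\lambda^{-K}\big(\|\nabla\cL\|_{L^\infty}\|y\|_{H^{K-1}}+\|\cL\|_{H^K}\|y\|_{H^2}\big)\\
&\preceq\lambda^{-1}[y].
\end{align*}
Similarly, $[\cR]\preceq(\|y\|_{L^\infty}+\|y\|_{L^\infty}^2)[y]$. Apply (B2) and Duhamel's formula to $y$ and to $\partial^\gamma y$. Taking suprema over times up to $s'$, we get
\[
\sup\,[y]/\g\preceq\theta^9+\theta^{1/2}\sup\,[y]/\g .
\]
The last term is absorbed, and \eqref{out2} follows.

By \eqref{out1}, $\|R_i\Psi'\|_{I_i}\le B$. Lemma \ref{energy} in the frames $R_i$ shows that after time $s'$ the $H^r$ norm of $\Psi'$ grows by a factor $\lesssim\e^{-N-1}$. Hence, on all of $[s,t^*]$,
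\[
\|\Psi\|_{H^r}+\|y\|_{H^r}+\|z\|_{H^r}\lesssim\lambda^{r+N}\quad(r\le K),\qquad \|\cR\|_{H^K}\lesssim\lambda^{K+3N+4}.
\]
Take $\nu=\lambda^{1.01}$ in the definition of $Q$. Since $K\ge400(N+3)$ and $\g\ge\theta^N$,
\begin{equation}\label{tail}
\|(1-Q)z\|_{L^\infty}+\|(1-Q)\cR\|_{L^2}\lesssim\lambda^{-N-8}\le\theta^{11}\g .
\end{equation}

\emph{Step 3: closing the bootstrap.}
Since $|\cR|\lesssim|\Psi||y|^2+|y|^3$, we can split $\cR=\cR_1+\cR_2$ pointwise, with
\[
|\cR_1|\lesssim|\Psi|(|w|^2+|z|^2)+|z|^3,\qquad |\cR_2|\lesssim|w|^3 .
\]
The term $\cR_2$ is controlled by the small $L^4$ norm in \eqref{w1}:
\[
\nu^{1/2}\|\cR_2\|_{L^{4/3}([s,t]\times\T^3)}\preceq\theta^{18-5.05}\g(t)\le\theta^{12}\g(t).
\]
Let $Dz_2=Q\cR_2$ with $z_2(s)=0$. Lemma \ref{str}, summed over unit intervals, gives $\|z_2(t)\|_{L^2}\preceq\theta^{12}\g(t)$. The function $z_1=z-z_2$ solves
\[
Dz_1=\cL z_1+\cL z_2-\mathcal E+Q\cR_1+(1-Q)\cR .
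\]
Let $X=\sup\|z\|_{L^2}/\g$. By \eqref{w1} and \eqref{boot},
\[
\|\cR_1/\g\|_{L^1L^2}\preceq\theta^{12}+\theta^{1/2}X .
\]
Now (B2), \eqref{w1} and \eqref{tail} give $X\preceq\theta^{11}+\theta^{1/2}X$. Therefore $X\preceq\theta^{11}$.

Finally, apply Lemma \ref{str} to $z$ on unit intervals, with $F_1=\cL z-\mathcal E+\cR_1$ and $F_2=\cR_2$. Together with \eqref{tail} it gives
\[
\|z\|_{[s,t^*]}\preceq\nu^{1.01}\theta^{11}\le\theta^{3/4}.
\]
This improves \eqref{boot}. By continuity and Lemma \ref{energy}, we may take $t^*=s^*$.
\end{proof}

\subsection{From an amplifier to a chain}
Let $\delta_0$ be a small absolute constant.

\begin{defn}
An \emph{amplifier} of scale $\e$ is a background of scale $\e$ with the following additional properties.
\begin{enumerate}[({A}1)]
\item There are a final interval $I_*=[\tau_*,s^*]$ with $|I_*|\le\frac14$, on which $\g=1$, a frame $R$ with $\|R\|\le\e^{-1/10}$, and a pulse $W$ of scale $\e$. They satisfy $[t_*-\e,t_*+\e]\subset I_*$ and $\|R\Psi-W\otimes e_2\|_{I_*}\le\delta_0$.
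\item There is a unit vector $f$ with the following property. Let $b_v$ solve \eqref{ray} along the crossing ray of $W$ with label $v$, with $b_v(s)=\g(s)f$. Then $Rb_v(\tau_*)=(\kappa,\kappa')$, where $\kappa\ge\e^{100}$ and $|\kappa'|\le\delta_0\kappa$.
\end{enumerate}
\end{defn}

\begin{prop}\label{ampchain}
Let $\Psi$ be an amplifier of scale $\e$ and order $K\ge400(N+3)$, with $\g\ge\theta^N$. If $\e$ is small, there are $s'\in I_*$ and a solution $\Psi'$ starting at $s$ which, from time $s'$, is a chain of scale $\theta$ and length $N$. It satisfies \eqref{out2} and the first estimate in \eqref{out1}. Moreover $\|\Psi'(s)-\Psi(s)\|_{H^r}\le C_{r,N}\lambda^r$ for every $r$.
\end{prop}

\begin{proof}
In this proof $\ell=\e^8$ is the parameter of the pulse $W$. We have $\|R\Psi\|_{I_*}\le B$. By the pigeonhole principle there is an interval $I'=[s',s'+3\ell]\subset[t_*+\frac\e2,t_*+\e]$ with
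\begin{equation}\label{quiet}
\|R\Psi\|_{I'}^2\lesssim\e^7 .
\end{equation}

Write $Rb_v(s')=\kappa(v)(1,\mu(v))$. By (A2) and Lemma \ref{lens} on $[\tau_*,s']$,
\[
\kappa(v)\ge\tfrac12\e^{100},\qquad \mu(v)=(1+v^2/\ell^2)^{-1}+O(\delta_0).
\]
We fix $\delta_0$ so small that $\mu(-\ell)<0.55$ and $\mu(0)>0.95$. Differentiating \eqref{ray} in $v$ and using (B1) and (B3), we get $|\partial_vb_v|\preceq\g$. Hence $|\mu'|\preceq1$.

For $1\le i\le N$, let $v_i$ be the first point of $[-\ell,0]$ at which $\mu$ equals
\[
\mu_i=0.6+\frac{i}{4N}.
\]
The $v_i$ increase, and the bound on $\mu'$ gives $v_{i+1}-v_i\ge4\theta$.

Let $W_i$ be the pulse of scale $\theta$ whose central ray is the crossing ray with label $v_i$, and whose focal time is $t_i=s'+(3\ell+v_i)/2$. At its focus, the coordinate $u$ of $W$ equals $2(s'-t_*)+3\ell$, which does not depend on $i$. So (C2) holds. Put $\tau_0=s'$, $\tau_N=s'+3\ell$, and $\tau_i=(t_i+t_{i+1})/2$ for $0<i<N$. Then (C1) holds, since the parameter $G$ of the scale $\theta$ is $1/\e$.

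Let $\sigma^2=4N/\e$, and define
\[
b_i=\frac{\sigma}{\kappa(v_i)}\,b_{v_i},\qquad
R_i=\begin{pmatrix}\sigma\mu_i&-\sigma\\ 1/\sigma&0\end{pmatrix}R .
\]
Then $|b_i|\le\e^{-300}\g$ by (B3). The $R_i$ are frames with
\[
R_ib_i(s')=e_2,\qquad \|R_i\|\le1/\e,\qquad R_{i+1}=\begin{pmatrix}1&1/\e\\0&1\end{pmatrix}R_i .
\]
By \eqref{quiet} and \eqref{ray},
\[
\|R_i\Psi\|_{I'}\lesssim\sigma\e^{7/2}\lesssim\e^3,\qquad \sup_{I'}|R_ib_i-e_2|\lesssim\sigma^2\e^7\lesssim\e^6 .
\]
So Proposition \ref{insert} applies on $[s,s'+3\ell]$, and \eqref{out1} gives (C3). The last assertion follows from Lemma \ref{pulse}.
\end{proof}

\section{Amplification II: Chains and plane waves}\label{s5}

\subsection{Proof of Proposition \ref{step}}
Let $\Psi$ be a regular chain of scale $\e$ and length $N$, and write $G=\e^{-1/P}$. We show that it is an amplifier of order $K=K_N$, with gain $\g=G^{j-N}$ on $[\tau_{j-1},\tau_j)$ and $\g=1$ on $I_N$.

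We have $\|R_j\Psi\|_{I_j}\le B$. By Lemma \ref{energy} and regularity,
\[
\|\Psi(t)\|_{H^K}\lesssim G^{N+1}\e^{-10(K+N)},
\]
which is at most $\e^{-20K}$. Interpolation with the conserved charge gives (B1).

In the frame $R_j$, solutions of the linearized equation and of the ray equation grow by at most an absolute factor on $I_j$. Each change of frame costs at most $2G$. Entering the first frame and leaving the last costs at most $G^2$. This gives (B2) and (B3). Property (A1) holds with $I_*=I_N$, $R=R_N$ and $W=W_N$.

By (C2), all the pulses have the same crossing rays, with the same labels. Let $f=R_1^{-1}e_1/|R_1^{-1}e_1|$, and write $R_jb_v(\tau_{j-1})=\kappa_j(1,\mu_j)$. Then $\kappa_1\ge G^{-N}$ and $\mu_1=0$. Suppose $|\mu_j|\le1/10$. Lemma \ref{lens} gives
\[
R_jb_v(\tau_j)=\kappa_j\big(1+O(G^{-1}),\,h_j\big),\qquad \tfrac13\le h_j\le\tfrac65 .
\]
After multiplication by $\left(\begin{smallmatrix}1&G\\0&1\end{smallmatrix}\right)$ we find
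\[
\kappa_{j+1}\ge G\kappa_j/4,\qquad |\mu_{j+1}|\le5/G .
\]
Thus $\kappa_N\ge4^{-N}G^{-1}$ and $|\mu_N|\le5/G$, which gives (A2).

Since $K_N\ge400(N'+3)$ and $\g(s)=\e^{(N-1)/P}\ge\theta^{N'}$, we can apply Proposition \ref{ampchain} with $N'$ pulses. It gives (a), (b) and (c). \qed

\subsection{A small plane wave}
The next lemma is where we use the absence of decay on the torus. Its point is that growth along rays matches the upper bound for the whole linearized flow.

\begin{lem}\label{plane}
Given $L\ge1$, there is an integer $\xi\ge1$ such that the following hold for small $\e$. Put
\[
T=L\e^{-2}\log(1/\e),\qquad \g(t)=\min\{1,e^{\e^2(t-T)}\}.
\]
The solution $\Psi_0$ with datum $2\e\,p_+\otimes(\cos\xi x_3,\sin\xi x_3)$ is global, is independent of $x_1$, and satisfies $|\Psi_0|=2\e$. On $[0,T+1]$ it is a background of scale $\e$ and of any fixed order. In (B2) and (B3) one may replace $\e^{-100}$ by $\e^{-1}$.

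For $\vs=\pm$, equation \eqref{ray} along rays of direction $\vs$ has a solution $b_\vs$ with $|b_\vs(0)|=\g(0)$ and $|b_\vs(T)|\ge\e$. These solutions satisfy
\[
|b_+(T)\cdot b_-(T)|\le\tfrac14\delta_0|b_+(T)||b_-(T)| .
\]
\end{lem}

\begin{proof}
Let $\eta$ be a small absolute multiple of $1/L$. Choose $\xi\ge\max(1,|M|/\eta)$. Then choose $T_0$ large in terms of $M,\xi,\eta$, and finally take $\e$ small. The constants in $O(\eta)$ below are absolute. Put $h=\e^2T_0$.

\emph{The solution.}
Write $\xi+iM=\omega e^{i\vartheta}$ with $\omega>0$ and $|\vartheta|\le\eta$. The matrix $H=\xi\alpha_3+M\beta$ has unit eigenvectors
\[
n_\pm=(p_+\pm e^{i\vartheta}p_-)/\sqrt2
\]
with eigenvalues $\pm\omega$. They satisfy $n_\pm^\dagger\beta n_\pm=\pm\sin\vartheta$ and $n_+^\dagger\beta n_-=i\cos\vartheta$.

In complex form the solution is $\psi=e^{i\xi x_3}U(t)$, where $U=c_+n_++c_-n_-$ and
\[
\dot U=-iHU+iV\beta U,\qquad V=U^\dagger\beta U,\qquad c_\pm(0)=\e .
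\]
Both $|U|^2$ and $U^\dagger HU-V^2/2$ are conserved. Hence $|c_\pm|=\e+O(\e^3)$ for all times, and (B1) holds. On any interval $[t_0,t_0+T_0]$,
\begin{equation}\label{free}
c_\pm(t)=e^{\mp i\omega(t-t_0)}c_\pm(t_0)+O(\e^3T_0).
\end{equation}
Let $2\Theta$ be a continuous argument of $c_+c_-$. The equation for $U$ gives
\[
2\dot\Theta=\e^{-2}V^2+O(\e^4),\qquad V=2\cos\vartheta\,\re(i\bar c_+c_-)+O(\e^4).
\]
By \eqref{free}, $\Theta(t_0+T_0)-\Theta(t_0)=h(1+O(\eta))$.

\emph{Growth along rays.}
Identify $\R^2$ with $\mathbb C$. Equation \eqref{ray} becomes
\[
\dot b=\tfrac i2(|a|^2b-a^2\bar b),\qquad a_+=c_++c_-,\quad a_-=e^{i\vartheta}(c_+-c_-).
\]
Up to $O(\eta\e^2)$, the means of $|a_\pm|^2$ and $a_\pm^2$ over $[t_0,t_0+T_0]$ are $2\e^2$ and $\pm2\e^2e^{2i\Theta(t_0)}$. For direction $\vs$, put $\widetilde b=e^{-i\Theta-i\vs\pi/4}b$. We obtain
\[
\widetilde b(t_0+T_0)=\widetilde b(t_0)+h\Big(\overline{\widetilde b(t_0)}+O(\eta)|\widetilde b(t_0)|\Big).
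\]
Thus every solution satisfies
\begin{equation}\label{rate}
|b(t)|\le2e^{(1+C\eta)\e^2(t-t')}|b(t')|,\qquad t'\le t .
\end{equation}
For a suitable absolute $C$, the cone $|\im\widetilde b|\le C\eta\re\widetilde b$ is invariant under each step of length $T_0$. In this cone $\re\widetilde b$ is multiplied by $1+h(1+O(\eta))$ at each step. An incomplete step changes $\widetilde b$ only by a relative error $O(h)$.

Let $b_\vs$ be the solution with $\widetilde b(0)=\g(0)$. Then
\[
|b_\vs(T)|\ge\tfrac12\e^{C\eta L},\qquad \arg b_\vs(T)=\Theta(T)+\vs\pi/4+O(\eta).
\]
By our choice of $\eta$, this proves (B3) and the assertions about $b_\pm$.

\emph{The linearized flow.}
Let $y$ be a solution of the linearized equation, written in complex form:
\[
(D+iM\beta)y=iV\beta y+2i(\re\zeta)\beta\psi,\qquad \zeta=\psi^\dagger\beta y .
\]
Then
\begin{equation}\label{id}
\frac d{dt}\|y\|_{L^2}^2=2\im\int_{\T^3}\zeta^2\,dx .
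\end{equation}
On $[t_0,t_0+T_0]$ we replace $\psi$ and $y$ in $\zeta$ by the free massive solutions with the same values at $t_0$. This changes the right side of \eqref{id} by $O(\e^2h)\|y(t_0)\|_{L^2}^2$.

For $m\in\mathbb Z^3$ let $\omega_m=(|m|^2+M^2)^{1/2}$. Split the Fourier coefficient $y_m$ of $y(t_0)$ into eigenvectors $y_{m,\pm}$ of $\alpha\cdot m+M\beta$ with eigenvalues $\pm\omega_m$. If $\omega_m=0$, take $y_{m,-}=0$. With $\boldsymbol\xi=(0,0,\xi)$, we have $\zeta=\sum_me^{i(m-\boldsymbol\xi)\cdot x}\zeta_m(t)$, where
\[
\zeta_m(t)=\sum_{j,j'=\pm}e^{i(j\omega-j'\omega_m)(t-t_0)}\,\overline{c_j(t_0)}\,n_j^\dagger\beta y_{m,j'} .
\]
Therefore $\int\zeta^2dx=(2\pi)^3\sum_m\zeta_m\zeta_{m'}$, where $m'=2\boldsymbol\xi-m$.

If $|m|=\xi$, let $\zeta_m^0$ be the sum of the two terms with $j=j'$; it is constant in time. Otherwise let $\zeta_m^0=0$. Put $\zeta_m^1=\zeta_m-\zeta_m^0$. The time frequencies occurring in $\zeta_m^1$ are separated from each other and from zero by a constant that depends only on $M$ and $\xi$. Also
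\[
\sum_{j,j'}|n_j^\dagger\beta y_{m,j'}|^2\le|y_m|^2 .
\]
Since $T_0$ is large, the mean of $|\zeta_m^1|^2$ is at most $\e^2(1+\eta)|y_m|^2$. For the same reason, the mean of $\zeta_m^0\zeta_{m'}^1$ is $O(\eta\e^2|y_m||y_{m'}|)$.

The product $\zeta_m^0\zeta_{m'}^0$ vanishes unless $|m|=|m'|=\xi$, which forces $m=m'=\boldsymbol\xi$. For that mode, the identity $H\beta+\beta H=2M$ gives
\[
n_j^\dagger\beta y_{m,j}=j\frac M\omega\, n_j^\dagger y_{m,j},
\]
so $|\zeta_m^0|=O(\eta\e|y_m|)$. By the Cauchy-Schwarz inequality and \eqref{id},
\[
\|y(t_0+T_0)\|_{L^2}^2\le\big(1+2h(1+C\eta)\big)\|y(t_0)\|_{L^2}^2 .
\]
Hence \eqref{rate} also holds for $\|y\|_{L^2}$. This proves (B2).
\end{proof}

\subsection{Proof of Proposition \ref{start}}
Take $\Psi_0$, $T$ and $\g$ from Lemma \ref{plane}, and let $K=K_N$. Note that $\g\ge\e^L$. We first insert one pulse, which turns $\Psi_0$ into an amplifier.

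Let $I_*=[T,T+2\e]$. Let $W$ be a pulse of scale $\theta_1=\e^P$, direction $+$ and focal time $T+\e$. Put $b=b_+/|b_+(T)|$, and let $R$ be the rotation with $Rb(T)=e_2$. Then
\[
|b|\le\e^{-2}\g,\qquad \|R\Psi_0\|_{I_*}\lesssim\e^{3/2},\qquad \sup_{I_*}|Rb-e_2|\lesssim\e^3 .
\]
Proposition \ref{insert} with $n=1$ gives a solution $\Psi_1$ on $[0,T+2\e]$ such that
\[
\|\Psi_1-\Psi_0\|_{[0,T]}\le\theta_1^{1/3},\qquad \|R\Psi_1-W\otimes e_2\|_{I_*}\le\e .
\]

We check that $\Psi_1$ is an amplifier of scale $\theta_1$ and order $K$, with the same gain $\g$. Property (B1) follows from \eqref{out2} on $[0,T]$ and from Lemma \ref{energy} on $I_*$. On $[0,T]$,
\[
\|\mathcal N'(\Psi_1)-\mathcal N'(\Psi_0)\|_{L^1L^\infty}\preceq\theta_1^{1/3}.
\]
By Duhamel's formula, the bounds (B2) and (B3) of Lemma \ref{plane} persist on $[0,T]$ with an extra factor $2$. On $I_*$, Gronwall's inequality costs only an absolute factor. Property (A1) has already been verified.

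The crossing rays of $W$ have direction $-$. Take $f=\pm b_-(0)/|b_-(0)|$. The same perturbation argument gives $|b_v(T)\mp b_-(T)|\preceq\theta_1^{1/3}$. Now $|b_-(T)|\ge\e$, and $b_-(T)$ is almost orthogonal to $R^{-1}e_2$. So (A2) holds for one choice of sign.

Proposition \ref{ampchain}, with $\theta_1$ in place of $\e$, gives a solution $\Psi$ that is a chain of scale $\theta_2=\e^{P^2}$ and length $N$ from a time $\tau_0\in I_*$. By \eqref{out2} and charge conservation, this chain is regular. The two applications of \eqref{out2} at $t=0$ give
\[
\|\Psi(0)-\Psi_0(0)\|_{H^k}\le2\e^{L}\theta_2^{-10k}=2\e^2 .
\]
Finally, $\|\Psi_0\|_{[0,T]}^2=4L\log(1/\e)$, and the two insertions add at most an absolute constant to $\|\Psi\|_{[0,\tau_0]}$. This gives the remaining bound. \qed

\section{Majorana condition: Proof of Theorem \ref{maj}}\label{s6}

For $\mu\ne0$, the frame $\operatorname{diag}(\mu^{-1},\mu)$ gives the symmetry
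\[
\psi\longmapsto\mu^{-1}\re\psi+i\mu\im\psi
\]
of \eqref{soler}. It preserves smoothness and the lifespan. Taking $\mu^2=\mathtt a/\mathsf A$ shows that $T(\mathtt a,\mathsf A)=T(\e,\e)$ with $\e^2=\mathtt a\mathsf A$. The two bounds on $T(\mathtt a,\mathsf A)$ now follow from Theorem \ref{main}.

By \eqref{data}, for all small $\e$ there are smooth data
\[
\psi_0^\e=\sqrt2\,\e\,e^{i\xi x_3}p_++O_{H^k}(\e^2)
\]
that blow up, where $\xi$ does not depend on $\e$. Let $\mathsf A\neq0$ and apply the symmetry with $\mu=\mathsf A/(\sqrt2\,\e)$. The new data still blow up, and they equal
\[
i\mathsf A\sin(\xi x_3)p_++O_{H^k}(\e).
\]
Letting $\e\to0$ proves the last assertion. For $\mathsf A=0$ we use $\psi_0^\e$ itself. \qed

\end{document}
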